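\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\EE}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Oh}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\hr}{\widehat{\rho}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\q}{\quad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
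\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{Prop}[Rem]{Proposition}
\newtheorem{Lem}[Rem]{Lemma}
\newtheorem{Cor}[Rem]{Corollary}
\newtheorem{Thm}[Rem]{Theorem}

\begin{document}
\title[K-polystable limits of moduli spaces of bundles]{K-polystable limits of moduli spaces of bundles at nodal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The moduli space of semistable vector bundles with fixed determinant on a smooth curve is a Fano variety, so that K-stability should single out one of its many degenerations. We identify this degeneration in every rank $r\ge 3$ and every degree, for all nodal curves without separating nodes whose components have large genus compared with the rank and the number of nodes. The degeneration given by conformal blocks is K-semistable. The K-polystable limit is a variety with a torus action which is built from the moduli spaces of parabolic bundles on the normalization, and it carries a K\"ahler--Einstein metric. The proof rests on a decomposition of a Frobenius direct image on the stack of parabolic bundles.
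\end{abstract}
\maketitle

\section*{Introduction.}

Let ${\mathcal{SU}}_C(r,d)$ be the moduli space of semistable vector bundles of rank $r$ with a fixed determinant of degree $d$ on a smooth complex projective curve $C$. When $C$ acquires nodes, there are several ways to let this space degenerate. One may take its closure in Pandharipande's moduli space of torsion free sheaves \cite{Pan}. For $d=0$, one may use the singular principal $\SL_r$-bundles of Mu\~noz Casta\~neda and Schmitt \cite{MCS}, whose moduli spaces depend on a polarization and a faithful representation. One may also use algebras of conformal blocks, following Manon \cite{Man}, Belkale and Gibney \cite{BG}, and Moon and Yoo \cite{MY}. The last two approaches were compared by Wilson \cite{Wil}. It is natural to ask whether the varieties ${\mathcal{SU}}_C(r,d)$ have a limit which is determined by their own geometry.

These varieties are Fano varieties, and K-stability makes the question precise. A family of K-semistable Fano varieties over a punctured curve has, after base change, a unique K-polystable limit, and a Fano variety is K-polystable if and only if it carries a K\"ahler--Einstein metric \cite{BX,LXZ}. The K-stability of ${\mathcal{SU}}_C(r,d)$ is among the problems collected by Xu and Zhuang \cite{XZ}. For rank two, we refer to Keller's thesis \cite{Kel} and to the preprint \cite{R2}. In higher rank, we know of no K-polystable limit at a singular curve that has been identified in the literature.

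In this paper, we fix a rank $r\ge 3$ and a number $c\ge 1$, and consider a connected curve $C_0$ with $c$ nodes, none of them separating, whose components have geometric genus at least $g_0(r,c)$. The curve may be reducible and need not be general. We will prove that the conformal blocks degeneration at $C_0$ is a K-semistable Fano variety and that its further degeneration by the factorization rules is K-polystable (Theorem \ref{thm:Main}). The latter variety is the algebraic counterpart of the imploded moduli spaces of Hurtubise, Jeffrey, and Sjamaar \cite{HJS}. It is the K-polystable limit of the moduli spaces along every smoothing of $C_0$ (Corollary \ref{cor:Limit}). In particular, ${\mathcal{SU}}_C(r,d)$ is K-semistable for a general curve of large genus.

The task is to bound the average vanishing order of parabolic theta functions along an arbitrary valuation. We will do this by reduction modulo a large prime. After a lemma from representation theory (Lemma \ref{lem:Rep}), we will show that a certain Frobenius direct image is built from exterior powers of the universal bundle at \emph{generic} points of the curve (Theorem \ref{thm:Frob}). This expresses volumes in terms of theta functions of bounded level. The trace pairing and the Heisenberg group then give the bound for one special parabolic weight (Proposition \ref{prop:Pairing}). Moving the generic points into the marked points transports it to the other weights (Proposition \ref{prop:Transfer} and Theorem \ref{thm:MainAux}).

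To conclude, we note the origin of some of the ideas. Theorem \ref{thm:Frob} is modelled on the theorem of Andersen and Haboush on the Steinberg module \cite{And,Hab}. Its proof obtains opers from the Hecke correspondence, as Beilinson and Drinfeld \cite{BD} and, in positive characteristic, Bezrukavnikov and Travkin \cite{BT} do. The generic points are the zeros of a nilpotent $p$-curvature, i.e., the spikes of Mochizuki \cite{Moc}. The role of Frobenius duality at half the anticanonical class of a Fano variety appears in work of Pande \cite{Pande}. Throughout, $r\ge 3$ and $N:=r(r-1)/2$.

\section{A lemma from representation theory}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $k_0\subset k$ the algebraic closure of the prime field. Let $R$ be the coordinate algebra of a smooth connected affine curve over $k$ which is defined over $k_0$. A \emph{representation} of the ind-group $\G:=\SL_r(R)$ is a homomorphism $\varrho\colon\G\lra\GL(U)$ of ind-groups with $\dim_k(U)<\infty$.

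Let $\ul y=(y_1,...,y_s)$ be a tuple of distinct points which carry labels $j_1,...,j_s\in\{\,1,...,r-1\,\}$. The case $s=0$ is allowed. Evaluation at these points defines a representation on $W_{\ul y}:=\bigotimes_l\bigwedge^{j_l}k^r$. More generally, let $t_l$ be a local parameter at $y_l$ and $T$ a $k[[t_1,...,t_s]]$-module of finite length. Then, $g\in\G$ acts on
\[
W(T):=W_{\ul y}\otimes_k T
\]
by $\bigotimes_l\bigwedge^{j_l}g(t_l)$.

\begin{Lem}
\label{lem:Rep}
{\rm i)} Every irreducible representation of $\G$ is a tensor product of irreducible representations of $\SL_r$, evaluated at distinct points.
\par
{\rm ii)} Let $p$ be large with respect to $r$ and $m$. A representation all of whose composition factors have the form $W_{\ul y}$ with $s\le m$ is a direct sum of representations $W(T)$.
\end{Lem}
\begin{proof}
The $k_0$-points of $\G$ are dense, and they are products of elementary matrices $x_{ij}(f)$ by \cite{BMS}. So, a representation is determined by its restriction to the elementary group $E_r(R)$.

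The set $I:=\{\,f\in R\,|\,\varrho(x_{ij}(f))=1\,\}$ does not depend on $(i,j)$. It is an ideal, because $[x_{12}(f),x_{23}(h)]=x_{13}(fh)$. It is non-zero, because a vector group of large dimension does not inject into $\GL(U)$.

i) By the commutator formula $[E_r(R),\SL_r(R,I)]=E_r(R,I)$ \cite{Vas}, the congruence subgroup $\SL_r(R,I)$ acts by scalars. We get an irreducible projective representation of $\SL_r(R/I)$. It is algebraic, since the big cell lifts to $E_r(R)$. Hence, it is trivial on the unipotent radical and comes from a representation $W$ of a product of copies of $\SL_r$. Now, $U$ and $W$ differ by a character, and this is trivial on the perfect group $E_r(R)$.

ii) Looking at the weights of the constant torus, we see that $a\mapsto\varrho(x_{ij}(af))$ is a polynomial of degree at most $m<p$. So, it is an exponential, and $U$ is determined by the action of $\mathfrak{sl}_r\otimes R/I$. This Lie algebra is a product of algebras $\mathfrak{sl}_r\otimes k[t]/(t^e)$. It suffices to treat one factor. For large $p$, its constant subalgebra acts semisimply, with isotypic components $\bigwedge^jk^r\otimes T_j$, $0\le j<r$. The space $\Hom_{\mathfrak{sl}_r}(\mathfrak{sl}_r\otimes\bigwedge^jk^r,\bigwedge^{j'}k^r)$ is spanned by the action if $j=j'$, and is zero otherwise. So, $\xi\otimes t^i$ acts on the $j$-th component as $\xi\otimes\tau_i$ with $\tau_i\in\End(T_j)$. For $j\ne0$, the bracket relations give $\tau_i=\tau_1^i$. This is the assertion.
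\end{proof}

\section{Parabolic bundles and the Frobenius morphism}
\label{sec:Frob}

Let $C$ be a smooth, possibly disconnected, projective curve and $\Sigma\subset C$ a set of at most $2c$ points which meets every component. All components are assumed to have large genus with respect to $r$ and $c$. Let $\X$ be the stack of $\SL_r$-bundles $E$ on $C$ with full flags at the points of $\Sigma$, and $n$ its dimension. We view the flag at $x$ as a periodic chain $E=E_0\supset E_1\supset\cdots\supset E_r=E(-x)\supset\cdots$.

Set $\LL:=\det R\Gamma(C,E)^{-1}$. An integer $\ell$, the \emph{level}, and weights $\la_x$ of $\SL_r$, $x\in\Sigma$, define the line bundle $\La=(\ell;\la_x)=\LL^{\ell}\otimes\bigotimes_x\Oh(\la_x)$. Here, for a dominant weight $\la_x$, the direct image of $\Oh(\la_x)$ is the corresponding Schur functor of the fiber of $E$ at $x$. We write these line bundles additively. Forgetting one of the $r$ members of the chain at $x$ is a $\PP^1$-bundle. The degrees of $\La$ on the fibers of these $r$ bundles are
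\[
\ell-\la_{x,1}+\la_{x,r},\q \la_{x,1}-\la_{x,2},\q...,\q\la_{x,r-1}-\la_{x,r}.
\]
We call them the \emph{coordinates} of $\La$ at $x$, and we call $\La$ \emph{dominant}, if all its coordinates are non-negative. Let $\rho$ be half the sum of the positive roots. The line bundle $\hr:=(r;\rho,...,\rho)$ has all coordinates equal to one, and $\omega_\X=-2\hr$ (see \cite{LS}). The \emph{type} of a bundle is the character by which the scalar automorphisms on the components of $C$ act on it.

Let $\X^\circ\subset\X$ be the locus where all proper subbundles have slope less than $-2c-3$. Its complement has codimension at least two. It is a gerbe over a smooth variety $X^\circ$, to which the bundles of type zero descend. Those $\La$ whose coordinates are positive are ample on $X^\circ$ \cite{Pau}. Replacing $E$ by $E_1$ at one point of each component, we see that $X^\circ$ is an open subset, with complement of codimension at least two, of a smooth projective variety $\ol X$. This is a flag bundle over a product of moduli spaces of coprime rank and degree.

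A tuple $\ul y$ of labelled points of $C$ defines the vector bundle $\W_{\ul y}:=\bigotimes_l\bigwedge^{j_l}E_{y_l}$ on $\X$. Its \emph{shape} $\ul s=(s_{ij})$ records the number of points with label $j$ on the $i$-th component. The bundles of shape $\ul s$ form a family over a product $C^{\ul s}$ of components of $C$. If $T$ is a sheaf of finite length on $C^{\ul s}$ which is supported at one point, we tensorize the family with $T$, push it forward to $\X$, and call the result $\W(T)$.

For the rest of this section, we work over $k$, the pair $(C,\Sigma)$ is defined over $k_0$, and $C$ is connected of genus $g$. Set $\omega:=\omega_C(\Sigma)$ and $\kappa:=\deg(\omega)$, so that $n=N\kappa+(r-1)(g-1)$. A tuple of $s$ points is \emph{generic}, if its field of definition has transcendence degree $s$ over $k_0$.

\begin{Thm}
\label{thm:Frob}
There is a multiple $m$ of $r$, depending only on $r$ and $\kappa$, such that the following holds for all $p$ which are large with respect to $r$ and $\kappa$. Let $(z_1,...,z_m)$ be generic, $\B:=\bigotimes_lE_{z_l}$, and $F$ the absolute Frobenius morphism of $\X$. Then,
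\[
\F:=F_\star\bigl((p-1)\hr\otimes\B\bigr)
\]
is a direct sum of bundles $\W(T)$ of type zero in which $T$ is supported at a generic tuple of at most $m$ points.
\end{Thm}

In the proof, we use the $k$-linear Frobenius morphism and mark its target by a prime. This does not affect genericity.

\subsection*{Connections with nilpotent $p$-curvature}
Set $b:=r^2\kappa$, fix a multiple $m>2rb$ of $r$, and assume $p>2rm$.

\begin{Lem}
\label{lem:Generic}
Let $(\V,\nabla)$ be a vector bundle of rank $r$ on $C$ with a connection which has logarithmic poles along $\Sigma$, nilpotent residues, and nilpotent $p$-curvature $\psi$. Let $\N\subset\V$ be a line subbundle whose Wronskian $\N^r\lra\det(\V)\otimes\omega^N$ has the divisor $z_1+\cdots+z_m$, for a generic tuple $(z_1,...,z_m)$. Then, the divisor of zeros of $\psi^{r-1}$ is $F^\star(S)$, where $S\subset C'$ is the sum of a generic tuple of at most $m$ points.
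\end{Lem}
\begin{proof}
At $x\in\Sigma$, the fiber of $\N$ is a cyclic line for the residue. So, the value ${\rm Res}^p-{\rm Res}$ of $\psi$ at $x$ is regular nilpotent. The kernels of the powers of $\psi$ thus form a full flag $\V_\bullet$ of horizontal subbundles. By Cartier descent, $\V_i/\V_{i-1}=F^\star({\mathcal A}_i)$, and $\psi$ induces non-zero maps $\psi_i\colon{\mathcal A}_{i+1}\lra{\mathcal A}_i\otimes\omega'$. Let $S_i$ be their divisors and $S:=\sum S_i$. After a twist, we may assume ${\mathcal A}_1=\Oh_{C'}$ and ${\mathcal A}_{i+1}={\mathcal A}_i\otimes\omega'(-S_i)$. Then, the ${\mathcal A}_i$ and the $\psi_i$ are defined over the algebraic closure $k_1$ of the field of definition of $S$.

We first show $H^1(\N^{-1}\otimes\V)=0$. Otherwise, there is a non-zero map $\V\lra\N\otimes\omega_C$. Let $\ol\V$ be the quotient of $\V$ by the largest horizontal subbundle in its kernel, and $u:=\rk(\ol\V)$. Generically, $\ol\V$ is generated under $\nabla$ by $\N$, and $\ol\V^\vee$ by $\N^{-1}\otimes\omega_C^{-1}$. The two Wronskians give $|\deg(\ol\V)-u\deg(\N)|\le b$. Since $\deg(\V)=r\deg(\N)+m-N\kappa$, we find
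\[
0<m-2rb\le u\deg(\V)-r\deg(\ol\V)\le rm+2rb<p.
\]
But the residues are nilpotent, so that $p$ divides $\deg(\V)$ and $\deg(\ol\V)$. This is a contradiction. By Riemann--Roch, we conclude
\begin{equation}
\label{eq:Quot}
h^0(\N^{-1}\otimes\V/\N)=m-n.
\end{equation}

Let ${\mathcal S}_0$ be the stack over $k_1$ of logarithmic connections with a horizontal flag whose graded pieces are identified with the $F^\star({\mathcal A}_i)$ and whose $p$-curvature induces the given maps $\psi_i$. Let $\mathfrak n\subset{\mathcal E}nd(\V)$ be the bundle of endomorphisms which lower the flag. Without the condition on the $p$-curvature, the deformation complex is $\nabla\colon F_\star(\mathfrak n)\lra F_\star(\mathfrak n\otimes\omega)$. Its Euler characteristic is $-N\kappa$. The variation of the $\psi_i$ is given, up to sign, by the Cartier operator of $\mathfrak n/[\mathfrak n,\mathfrak n]$, a surjection $F_\star(\mathfrak n\otimes\omega)\lra\bigoplus\Oh_{C'}(S_i)$. Replacing the second term by the kernel of this surjection, we get the deformation complex ${\mathcal K}$ of ${\mathcal S}_0$. Generically, the image of $\nabla$ contains $[\psi,\mathfrak n]=[\mathfrak n,\mathfrak n]$. Hence, ${\mathcal H}^1({\mathcal K})$ is a torsion sheaf, and ${\mathbb H}^2({\mathcal K})=0$. So, at our point,
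\[
\dim({\mathcal S}_0)\le-\chi({\mathcal K})=N\kappa-\sum\chi\bigl(\Oh_{C'}(S_i)\bigr)=n-\deg(S).
\]
By \eqref{eq:Quot}, the stack ${\mathcal S}$ which also remembers $\N$ has dimension at most $m-\deg(S)$ there. Near our point, it has no automorphisms, because they are unipotent and $\N$ generates $\V$ generically. The Wronskian maps this neighborhood to the $m$-th symmetric product of $C$. Therefore,
\[
m-{\rm trdeg}(k_1/k_0)\le m-\deg(S)\q\hbox{and}\q 0\le m-\deg(S).
\]
This proves the lemma.
\end{proof}

\subsection*{The Hecke correspondence. Proof of Theorem \ref{thm:Frob}}
{\bfseries Step 1.} On the fibers of each of the $\PP^1$-bundles above, $(p-1)\hr\otimes\B$ is a sum of copies of $\Oh(p-1)$, and $F_\star(\Oh_{\PP^1}(p-1))$ is trivial. By flat base change, the coherent sheaf $\F$ is a pullback along each of these $\PP^1$-bundles. By induction on the length, it is trivial on every Bott--Samelson variety formed with the bundles at a point $x\in\Sigma$. So, its fibers have constant dimension, it is locally free, and it comes from the stack of $\SL_r$-bundles. The affine flag variety at $x$ is reduced and its Schubert varieties are normal \cite{Fal}. Hence, $\F$ is trivial on it.

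Now, fix $x$. The stack of $\SL_r$-bundles is the quotient of the affine Grassmannian by $\G=\SL_r(\Oh(C'\setminus\{x\}))$ \cite{BL,Fal}. Thus, $\F$ is associated with a representation $U$ of $\G$, and $\End(\F)=\End_\G(U)$. Let $W=\bigotimes_lL(\la^{(l)})$ be a composition factor of $U$, the $l$-th factor being non-trivial and evaluated at $y_l$. By Lemma \ref{lem:Rep} and Lemma \ref{lem:Generic}, it suffices to construct a triple $(\V,\nabla,\N)$ as in the latter lemma, such that
\begin{equation}
\label{eq:Goal}
\sum_l\bigl(\la^{(l)}_1-\la^{(l)}_r\bigr)\cdot y_l\le S.
\end{equation}

{\bfseries Step 2.} Let $Y$ be the moduli space of stable bundles of rank $r$ and arbitrary determinant with full flags at $\Sigma$. Let $J$ be the Jacobian and $Y^\circ$ the image of the \'etale map $\X^\circ\times J\lra Y$. Set
\[
\M:=\omega_Y^{(1-p)/2}\otimes\bigotimes_lE_{z_l}\otimes\det(E_x)^{-m/r}\q\hbox{and}\q\F_Y:=F_\star(\M).
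\]
The pullback of $\F_Y$ to $(\X^\circ\times J)'$ is $\F\boxtimes{\mathcal P}$, for a vector bundle ${\mathcal P}$ on $J'$.

Let $H$ parameterize a point $y\in C$, a point $E\in Y^\circ$, and an inclusion $E\subset\widetilde E$ of bundles with chains, such that all quotients $\widetilde E_i/E_i$ are isomorphic to $k(y)$. We have the maps
\[
q=(E,y)\colon H\lra Y^\circ\times C\q\hbox{and}\q\pi=(\widetilde E,y)\colon H\lra Y\times C.
\]
Away from $\Sigma$, the map $q$ is a $\PP^{r-1}$-bundle with $\Oh(-1)=\widetilde E/E$. Near $\Sigma$, it is Drinfeld's local model, so that it is projective and semistable \cite{Gor}. Locally on $H$, the same description applies to $\pi$. Let $\Omega_q$ and $\Omega_\pi$ be the bundles of relative logarithmic differentials and $\omega_q:=\det(\Omega_q)$. Set $\eta:=c_1(\Oh(1))$. For large $p$, the sheaves $R^iq_\star(\Omega_q^j)$ are locally free, because this holds in characteristic zero \cite{Ste} and the local model depends only on $r$. So, they vanish for $i\ne j$. For $i=j$, they are generated by $\eta^j$, because $\eta^{r-1}$ has trace one.

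We claim that
\begin{equation}
\label{eq:Dual}
\Omega_\pi\cong\Omega_q^\vee\otimes\omega\q\hbox{and}\q\pi^\star(\omega_Y)\cong q^\star(\omega_Y)\otimes\omega_q^2\otimes\omega^{1-r}.
\end{equation}
Away from $\Sigma$, the two relative tangent spaces are $\Hom(\widetilde E/E,E(y)/\widetilde E)$ and $\Hom(E/\widetilde E(-y),\widetilde E/E)$. Composition is a perfect pairing into $\omega_C^{-1}$. It remains to examine the generic points of the divisor over a point of $\Sigma$. Let $\zeta$ be a coordinate there and $t:=\zeta(y)$. After renumbering the chain, the inclusion is given in adapted bases by
\[
\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}
\begin{pmatrix}\zeta-t&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\zeta\beta&1\end{pmatrix},
\]
with blocks of sizes $1$ and $r-1$. Here, $\alpha$ and $\beta$ are coordinates on the fibers of $\pi$ and $q$. The pairing sends $\partial_{\alpha_i}\otimes\partial_{\beta_j}$ to $\pm\delta_{ij}\,t\partial_t$. This proves the first isomorphism. The second one follows by computing $\omega_H$ in two ways.

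Let $\Omega$ be the bundle of logarithmic differentials of $H$ relative to $\widetilde E\in Y$. The Kodaira--Spencer class of $0\lra\omega\lra\Omega\lra\Omega_\pi\lra0$ defines a section of $R^1q_\star(\Omega_q)$. It equals $\pm\eta$. Indeed, for $y\notin\Sigma$, we have $\Omega^\vee=\Hom(E_y,\widetilde E/E)$, and the sequence restricts to the Euler sequence on the fibers of $q$.

{\bfseries Step 3.} The bundle ${\mathcal Q}:=\pi^\star(\M)\otimes\omega_q^p$ has a canonical connection relative to $\widetilde E\in Y$. The differential of $\Omega_\pi^\bullet\otimes{\mathcal Q}$ is linear over $\Oh_C$ and over $p$-th powers. So,
\[
\VV:={\mathbb R}^{r-1}q_\star(\Omega_\pi^\bullet\otimes{\mathcal Q})
\]
is a sheaf on $(Y^\circ)'\times C$. It has a logarithmic Gau\ss--Manin connection $\nabla$ in the direction of $C$.

We begin with the Hodge filtration. By \eqref{eq:Dual}, $\Omega_\pi^i\otimes{\mathcal Q}$ is the product of $\Omega_q^{r-1-i}\otimes\bigotimes_l\widetilde E_{z_l}$ and a line bundle from $Y^\circ\times C$. Near $y=z_l$, with local parameter $t$, we have $E_{z_l}\subset\widetilde E_{z_l}\subset t^{-1}E_{z_l}$. The quotients are $\Oh(-1)$ and $T_{\PP^{r-1}}(-1)$ on the divisor $t=0$. On $\PP^{r-1}$, the bundles $\Omega^j(-1)$, $j<r-1$, are acyclic, and $\Omega^{r-1}\otimes T_{\PP^{r-1}}(-1)$ is one of them. So, the Hodge spectral sequence is concentrated in total degree $r-1$, and there is a line bundle $\N_0$ on $C$ with
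\[
{\rm gr}^0(\VV)=\F_Y\boxtimes\N_0(z_1+\cdots+z_m),\q{\rm gr}^i(\VV)=\F_Y\boxtimes(\N_0\otimes\omega^i),\q i=1,...,r-1.
\]
The maps ${\rm gr}^i(\VV)\lra{\rm gr}^{i-1}(\VV)\otimes\omega$ induced by $\nabla$ are cup products with the Kodaira--Spencer class. Up to sign, they are therefore the natural inclusions.

By the Cartier isomorphism (\cite{Kato}, Theorem 4.12), the conjugate spectral sequence has the terms
\[
E_2^{j,i}=F_C^\star\Bigl(R^jq'_\star\bigl(\Omega_{q'}^{r-1-i}\otimes\pi'^\star(\F_Y)\bigr)\otimes\omega'^i\Bigr),
\]
with their canonical connections. By Step 1, applied after renumbering a chain, $\pi'^\star(\F_Y)$ is trivial on the fibers of $q'$ over $\Sigma$, and thus on the nearby fibers. There, the spectral sequence degenerates. So, the residues and the $p$-curvature $\psi$ of $\nabla$ are nilpotent.

Katz's formula says that $\psi$ lowers the conjugate filtration and acts on its graded pieces, up to sign, by the Frobenius pullback of the Kodaira--Spencer class (\cite{Katz}, \S 3; see \cite{Og} for coefficients). Its proof is a computation in the \v Cech--de Rham complex which is linear over $p$-th powers and over functions of $\widetilde E$, so that it applies to ${\mathcal Q}$. Hence, $\psi^{r-1}$ is, up to sign, the composition
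\[
\VV\lra E_2^{0,r-1}\stackrel{\eta^{r-1}}{\lra}E_2^{r-1,0}\otimes\omega^{p(r-1)}\lra\VV\otimes\omega^{p(r-1)}.
\]
For a vector bundle ${\mathcal E}$ on $H'$, adjunction and duality give maps $q'^\star q'_\star({\mathcal E})\lra{\mathcal E}\lra q'^\star R^{r-1}q'_\star(\omega_{q'}\otimes{\mathcal E})$. Where ${\mathcal E}$ is trivial on the fibers, their composition is $\eta^{r-1}$. We conclude:
\begin{equation}
\label{eq:Factor}
\hbox{on $H'\times_{C'}C$, the pullback of $\psi^{r-1}$ factorizes over $\pi'^\star(\F_Y)\otimes\omega^{p(r-1)}$.}
\end{equation}

{\bfseries Step 4.} Locally on $C$, let $\partial$ generate $\omega^{-1}$ and let $e\colon\F_Y\lra\VV$ be the inclusion of the smallest piece of the Hodge filtration. Away from the $z_l$, the maps $e,\partial e,...,\partial^{r-1}e$ identify $\VV$ with $\F_Y^{\oplus r}$. So,
\begin{equation}
\label{eq:ODE}
\partial^re=\sum_{i<r}(\partial^ie)\circ u_i,
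\end{equation}
for functions $u_i$ with values in the finite dimensional algebra $\End(\F_Y)$.

The values of the $u_i$ commute with each other. To see this, repeat the construction for simultaneous modifications at two general points of $C$. We get an integrable connection in two variables and a map $e_{12}$, such that the $\partial_1^i\partial_2^je_{12}$, $0\le i,j<r$, form a basis. The identification \eqref{eq:Dual} for the double modification does not depend on the order of the two points, up to sign. The forms of top degree in the second direction constitute a subcomplex whose direct image is $\VV$, compatibly with $\partial_1$. So, $e_{12}$ satisfies \eqref{eq:ODE} in the first variable, and likewise in the second one. Computing $\partial_1^r\partial_2^re_{12}$ in both orders gives the claim.

Let ${\mathsf A}$ be the commutative algebra generated by these values. Near $z_l$, the last member of the basis has to be replaced by $t^{-1}(\partial^{r-1}e+\sum_{i<r-1}(\partial^ie)\circ w_i)$, with $\partial=\partial_t$. Differentiation shows that $w_i$ is the residue of $u_i$, so that it lies in ${\mathsf A}$. Altogether,
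\[
\VV=\F_Y\otimes_{\mathsf A}\V_{\mathsf A},
\]
for a locally free ${\mathsf A}\otimes\Oh_C$-module $\V_{\mathsf A}$ of rank $r$ with a connection and a filtration. For every maximal ideal $\mathfrak m\subset{\mathsf A}$, the quotient $\V_{\mathsf A}/\mathfrak m\V_{\mathsf A}$ satisfies the assumptions of Lemma \ref{lem:Generic}.

{\bfseries Step 5.} We have ${\mathsf A}\subset\End_\G(U)\otimes\End({\mathcal P})$. Refining the socle filtration of $U$ by isotypic components, we find an ${\mathsf A}$-stable subquotient $\W\boxtimes{\mathcal P}_1$ of $\F\boxtimes{\mathcal P}$. Here, $\W$ is associated with $W$, the bundle ${\mathcal P}_1$ is a sum of copies of ${\mathcal P}$, and ${\mathsf A}$ acts on ${\mathcal P}_1$. Choose $\mathfrak m$, such that ${\mathcal P}_1/\mathfrak m{\mathcal P}_1$ has positive rank, and set $\V:=\V_{\mathsf A}/\mathfrak m\V_{\mathsf A}$.

Fix $l$ and write $\la:=\la^{(l)}$. Let $\Delta=\Spec(k[[t]])$ be the formal disc in $C$ over $y_l$. We restrict \eqref{eq:Factor} to the fiber of $\pi'$ over $\{\widetilde E\}\times\Delta$, for a general $\widetilde E$. This fiber is $\PP^{r-1}\times\Delta$ or, if $y_l\in\Sigma$, a proper modification of it, which makes no difference for global sections. It lifts to $(\X^\circ\times J)'$, and the second component of the lift depends only on $t$. On this fiber, $\psi^{r-1}$ factorizes over a trivial bundle.

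The same is true on the subquotient $\W\otimes({\mathcal P}_1\otimes_{\mathsf A}\V_{\mathsf A})$. In fact, for $t\ne0$, all members of the filtration are trivial on $\PP^{r-1}$. So, their images in the trivial bundle are constant, and we may pass to the quotient of two saturated images. Consequently, for every matrix entry $h\in k[[t]]$ of $\psi^{r-1}$ on ${\mathcal P}_1\otimes_{\mathsf A}\V_{\mathsf A}$, the map $h\cdot{\rm id}_\W$ factorizes over a trivial bundle.

Up to a trivial factor, $\W$ is the family of lattices $\gamma\cdot{\rm diag}(t^p,1,...,1)\cdot L(\la)[[t]]$, $\gamma\in\GL_r(k)$. Since $L(\la)$ is irreducible, their intersection is $t^{p\la_1}L(\la)[[t]]$ and their sum is $t^{p\la_r}L(\la)[[t]]$. By the factorization, $h$ maps the sum into the intersection. So, $t^{p(\la_1-\la_r)}$ divides $h$. Reduction modulo $\mathfrak m$ gives \eqref{eq:Goal}. Finally, $\F$ has type zero, because $p$ is odd and $r$ divides $m$.\qed

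\section{Volumes of valuations}
\label{sec:Vol}

Now, we work over $\C$, and $C$ may again be disconnected. The numbers $r$ and $c$ are fixed. The symbol $o(1)$ refers to the limit in which the genera of all components tend to infinity. It is uniform in $(C,\Sigma)$ and in the valuations and thresholds introduced below. The group $\Gamma$ of $r$-torsion line bundles on $C$ acts on $\X$ by tensor product.

A \emph{test} consists of a smooth variety $B$, a prime divisor $Z\subset B$, and a generically \'etale morphism $\phi\colon B\lra\X$, such that the bundle at a general point of $Z$ has no subbundle of slope greater than $2c$ on any component. Its \emph{log discrepancy} is $A:=1+\ord_Z({\rm Jac}(\phi))$. For a section $s$ of a vector bundle on $\X$, we set
\[
v(s):=\min\bigl\{\,\ord_Z\bigl((\gamma\circ\phi)^\star(s)\bigr)\,\big|\,\gamma\in\Gamma\,\bigr\}.
\]
We write $H^0(-)_{\ge\tau}$ for the subspace where $v\ge\tau$, and define
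\[
\Vol(\La,\tau):=\lim_j\frac{\dim H^0(\X,j\La)_{\ge j\tau}}{j^n},\q\Vol(\La):=\Vol(\La,0),
\]
$j$ running through sufficiently divisible integers.

Each $\ord_Z\circ(\gamma\circ\phi)^\star$ induces a divisorial valuation on $\ol X$. On sections of $\La$, it differs from this valuation by a linear function of $\La$. So, there are a smooth projective model $\widetilde X\lra\ol X$ and prime divisors $Z_i$ on it, such that, for $\La$ of type zero,
\begin{equation}
\label{eq:Model}
H^0(\X,\La)_{\ge\tau}=H^0\Bigl(\widetilde X,\La-\sum\lceil c_i(\La,\tau)\rceil\cdot Z_i\Bigr).
\end{equation}
Each $c_i$ is a maximum of finitely many rational linear forms. Therefore, $\Vol(\La,\tau)$ is homogeneous, continuous, and log-concave \cite{LM}.

Let ${\mathfrak P}$ be the open polytope of real classes $\Xi=(1;\xi_x)$ with positive coordinates. For $\Xi\in{\mathfrak P}$, we introduce
\[
\Phi(\Xi,\tau):=\frac{\Vol(\Xi,\tau)}{\Vol(\Xi)}\q\hbox{and}\q S(\Xi):=\int_0^\infty\Phi(\Xi,\tau)\,d\tau.
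\]

\subsection*{The Verlinde formula}
We state the formulas for a connected curve of genus $g$. In general, one takes the product over the components. Let $\La$ be dominant of level $a-r\ge1$. Write $\chi_\La$ for the product of the characters of the $\la_x$, $e_j$ for the character of $\bigwedge^j\C^r$, $\delta$ for the Weyl denominator, and $t_\mu:=\exp(2\pi i\mu/a)$. For a tuple $\ul y$ of distinct points in $C\setminus\Sigma$ of shape $\ul s$, the Verlinde formula \cite{Bea,LS,TUY} reads
\begin{equation}
\label{eq:Verlinde}
h^0(\X,\La\otimes\W_{\ul y})=(ra^{r-1})^{g-1}\sum_\mu\chi_\La(t_\mu)\cdot e(t_\mu)^{\ul s}\cdot|\delta(t_\mu)|^{2-2g}.
\end{equation}
The sum runs over the strictly dominant weights with $\mu_1-\mu_r<a$.

Let $\La$ have type zero. We apply \eqref{eq:Verlinde} to $j(\hr+\La)-\hr$ and let the odd number $j$ tend to infinity. The character of $j(\la+\rho)-\rho$ at $t$ is $\chi_\la(t^j)\delta(t^j)/\delta(t)$, and the $r$ corners of the alcove contribute equally. With $\jmath(\xi):=\prod_{\alpha>0}\sin(\pi\alpha(\xi))/(\pi\alpha(\xi))$, we obtain Witten's formula \cite{Wit}
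\begin{equation}
\label{eq:Witten}
\Vol(\hr+\La)=r\cdot(ra^{r-1})^{g-1}\sum_\mu\chi_\La(t_\mu)\cdot|\delta(t_\mu)|^{2-2g}\cdot\jmath(\mu/a)^\kappa.
\end{equation}
Here, $\mu$ runs over all strictly dominant weights for which $t_\mu$ is regular. Up to a common constant, the term of $\mu$ is a product of Weyl numerators, divided by $\prod_{\alpha>0}\alpha(\mu)^\kappa$. So, the term $\mu=\rho$ dominates. Uniformly on ${\mathfrak P}$, we find
\begin{equation}
\label{eq:Haar}
\Vol(\Xi)={\rm const}\cdot\Bigl(\prod_{x\in\Sigma}\prod_{\alpha>0}\sin\bigl(\pi\alpha(\xi_x)\bigr)+o(1)\Bigr).
\end{equation}

\subsection*{Reduction to bounded level}
Let $f_{\ul s}(\La,\tau)$ be the dimension of $H^0(\X,\La\otimes\W_{\ul y})_{\ge\tau}$, for a general tuple $\ul y$ of shape $\ul s$.

\begin{Prop}
\label{prop:Approx}
There are numbers $\nu_{\ul s}\ge0$, indexed by finitely many shapes of type zero, such that
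\[
\sum_{\ul s}\nu_{\ul s}\cdot f_{\ul s}(\La,\tau)\le\Vol(\hr+\La,\tau)\le\sum_{\ul s}\nu_{\ul s}\cdot f_{\ul s}(\La,\tau-A)
\]
holds for every $\tau$ and every dominant $\La$ of type zero. The measure $\nu$ is a product over the components of $C$.
\end{Prop}
\begin{proof}
We spread all data out over a finitely generated subring of $\C$ and choose a sequence of closed points which eventually leaves every proper closed subset. We denote their characteristics by $p$. Apply Theorem \ref{thm:Frob} to each component, with independent generic points. The external product $\F=F_\star((p-1)\hr\otimes\B)$ is a sum of bundles $\W(T)$ with generic supports. It has rank $p^n\rk(\B)$. After passing to a subsequence, the total length of the sheaves $T$ of shape $\ul s$, divided by $p^n\rk(\B)$, converges to a number $\nu_{\ul s}$.

We may assume that $\tau$ is rational. By generic flatness, the spaces $H^0(\La\otimes\W_{\ul y})$, computed on $\ol X$, form a vector bundle over a dense open subset of the model of $C^{\ul s}$. The subspaces where $v\ge\tau$ form a subbundle, and both commute with base change. So, for almost all members of the sequence,
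\[
\dim H^0\bigl(\La\otimes\W(T)\bigr)_{\ge\tau}={\rm length}(T)\cdot f_{\ul s}(\La,\tau).
\]

A section $s$ of $\La\otimes\F$ is the same as a section $\widetilde s$ of $((p-1)\hr+p\La)\otimes\B$. We claim
\begin{equation}
\label{eq:Compare}
p\cdot v(s)\le v(\widetilde s)\le p\cdot\bigl(v(s)+A\bigr).
\end{equation}
The first inequality holds, because $\widetilde s$ is the image of $F^\star(s)$. For the second one, let $\check\F$ be defined as $\F$, but with $\B^\vee$. It is locally free, by Step 1 above. The trace ${\rm Tr}\colon F_\star(\omega_\X^{1-p})\lra\Oh_\X$ induces a perfect pairing between $\F$ and $\check\F$ on $\X^\circ$, and hence on $\X$. Choose coordinates $z$ on $B$ with $Z=\{z_1=0\}$. A rational section $\sigma=h\cdot(dz)^{1-p}$ of $\phi^\star(\omega_\X^{1-p})$ has order $\ord_Z(h)+(p-1)(A-1)$, and its trace has order at least $(\ord_Z(h)-p+1)/p$. Thus,
\begin{equation}
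\label{eq:Trace}
\ord_Z\bigl({\rm Tr}(\sigma)\bigr)\ge\ord_Z(\sigma)/p-A.
\end{equation}
The same holds for the translates of $\phi$. Pairing $s$ with a local basis of $\check\F$ gives the second inequality in \eqref{eq:Compare}.

By \eqref{eq:Model} and Proposition \ref{prop:ModP} in the appendix, the dimension of the space of sections $\widetilde s$ with $v(\widetilde s)\ge p\tau$, divided by $p^n\rk(\B)$, converges to $\Vol(\hr+\La,\tau)$. The assertion follows.
\end{proof}

\subsection*{The estimate for a special weight}
Let $\beta$ be the minimum of $v$ on $H^0(\X,\LL)$.

\begin{Lem}
\label{lem:Base}
We have $\beta=o(1)\cdot A$.
\end{Lem}
\begin{proof}
The base ideal of $\LL$ is $\Gamma$-invariant, and it is the product of the base ideals belonging to the components. So, it suffices to show that, for a connected curve of genus $g$, its log canonical threshold at a bundle $E$ without subbundles of slope greater than $2c$ is at least $g/(r^2+2cr)$.

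For a general line bundle $\xi$ of degree $j$, let $E^\xi\subset E$ be the subbundle which is generically generated by the sections of $E\otimes\xi$. Its rank $r_j$ is the increment of the general value of $h^0(E\otimes\xi)$ from degree $j-1$ to degree $j$. Suppose $0<r_{j-1}=r_j$. Then, $E^\xi=E^{\xi(y)}$, for general $\xi$ of degree $j-1$ and general $y$. Since the differences of points generate the Jacobian, $E^\xi$ is a fixed subbundle $E'$. Twisting by a general point does not change $h^1(E'\otimes\xi)$, so that this number is zero. Hence, $\chi(E'\otimes\xi)>0$, and $j>g-2c$. So, the positive $r_j$ increase strictly up to $j=g-2c$. For a general $\xi$ of degree $g-1$, we get
\[
e:=h^0(E\otimes\xi)\le r^2+2cr.
\]

We may assume $e>0$. The theta function of $\xi$ vanishes at $E$ to order at least $e$. Its term of degree $e$ at $w\in H^1({\mathcal E}nd_0(E))$ is the determinant of $w\colon H^0(E\otimes\xi)\lra H^1(E\otimes\xi)$. Let $w$ be a general point of a component of the common zero set of these forms. For general $\xi$, the rank of the cup product is constant on this component near $w$. Choose non-zero elements $s\in H^0(E\otimes\xi)$ in its kernel and $s'\in H^0(E^\vee\otimes\xi^{-1}\otimes\omega_C)$ orthogonal to its image. Then, the Higgs field $s\otimes s'$ is conormal to the component at $w$. It is traceless, because $\xi$ is general. Its image and its zeros determine $\xi$ up to finitely many choices. So, the component has codimension at least $g$.

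Hence, the base ideal restricts on a general smooth germ of dimension $g$ to an ideal whose integral closure contains the $e$-th power of the maximal ideal. By inversion of adjunction, its log canonical threshold is at least $g/e$.
\end{proof}

\begin{Lem}
\label{lem:Heisenberg}
Let $\ul y$ be a general tuple of type zero. Suppose that $V\subset H^0(\LL\otimes\W_{\ul y})$ and $V'\subset H^0(\LL\otimes\W_{\ul y}^\vee)$ are subspaces whose products lie in $H^0(\LL^2)_{>2\beta}$. Then, $\dim(V)+\dim(V')\le h^0(\LL\otimes\W_{\ul y})$.
\end{Lem}
\begin{proof}
By \eqref{eq:Verlinde}, both spaces of sections have dimension $|\Gamma|^{1/2}$. The group $\Gamma$ acts projectively on them. The commutator is that for $\LL$, i.e., the Weil pairing \cite{BNR}. So, both spaces are irreducible.

Not all products lie in $H^0(\LL^2)_{>2\beta}$. To see this, let two points with labels $i$ and $j$ come together. The representation $\bigwedge^i\C^r\otimes\bigwedge^j\C^r$ is the sum of $\bigwedge^{i+j\bmod r}\C^r$ and of representations with $\la_1-\la_r=2$. The latter contribute no sections at level one. So, the dimensions do not jump, and the pairing specializes to the pairing for a shorter tuple. Repeating this, we arrive at the multiplication of $H^0(\LL)$, which takes a value with $v=2\beta$. The claim follows by semicontinuity.

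Now, consider the admissible pairs $(V,V')$ with maximal sum of dimensions. With $(V_1,V_1')$ and $(V_2,V_2')$, the pairs $(V_1+V_2,V_1'\cap V_2')$ and $(V_1\cap V_2,V_1'+V_2')$ are admissible, and hence maximal. So, there is a unique maximal pair with the largest $V$. It is $\Gamma$-invariant. By irreducibility and the claim, one of its members is zero.
\end{proof}

\begin{Prop}
\label{prop:Pairing}
Set $\Xi_*:=(\hr+\LL)/(r+1)$. If $(r+1)(\tau+\tau')>A+2\beta$, then
\[
\Phi(\Xi_*,\tau)+\Phi(\Xi_*,\tau')\le1.
\]
In particular, $S(\Xi_*)\le(A+2\beta)/(2r+2)$.
\end{Prop}
\begin{proof}
We use the setting of the proof of Proposition \ref{prop:Approx} and assume that $\tau$ and $\tau'$ are rational. Let $V\subset H^0(\LL\otimes\F)$ and $V'\subset H^0(\LL\otimes\check\F)$ be defined by $v(\widetilde s)\ge p(r+1)\tau$ and $v(\widetilde s)\ge p(r+1)\tau'$. By \eqref{eq:Trace}, their products lie in $H^0(\LL^2)_{>2\beta}$.

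Choose a filtration of $\F$ whose graded pieces are bundles $\W_{\ul y}$ at generic tuples, and give $\check\F=\F^\vee$ the dual filtration. The conclusion of Lemma \ref{lem:Heisenberg} says that a closed subset of a product of Grassmannians is empty. So, it holds for almost all members of the sequence, and we may apply it to the corresponding graded pieces of $V$ and $V'$. Summation gives $\dim(V)+\dim(V')\le h^0(\LL\otimes\F)$. We divide by $p^n\rk(\B)$ and pass to the limit. The last assertion follows by integration.
\end{proof}

\subsection*{Independence of the weight}
Fix an integer $a>r+1$ and set $b_j:=e_j(t_\rho)>0$. We view $\ul s$ as a random variable whose law is proportional to $\nu_{\ul s}\cdot b^{\ul s}$, and write $\EE$ for the expectation.

\begin{Lem}
\label{lem:CLT}
Let $a$ be large with respect to $r$, and fix an integer $M>0$. Then,
\[
\EE\bigl(h(\ul s-M\cdot\ul1)-h(\ul s)\bigr)=o(1),
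\]
uniformly for all functions $h$ with values in $[0,2]$ which are non-increasing in every entry.
\end{Lem}
\begin{proof}
First, let $C$ be connected, and set $G(t):=\sum\nu_{\ul s}\cdot e(t)^{\ul s}$. This function is invariant under the center of $\SL_r$. Proposition \ref{prop:Approx} for $\tau=0$ gives $\Vol(\hr+\La)=\sum\nu_{\ul s}\cdot h^0(\La\otimes\W_{\ul y})$. We insert \eqref{eq:Verlinde} and \eqref{eq:Witten}, group the terms of \eqref{eq:Witten} by the conjugacy class of $t_\mu$, and average over the center. The characters $\chi_\La$ of type zero span the center-invariant functions on the classes occurring in \eqref{eq:Verlinde}. With the weight lattice $P$, we infer
\[
G\bigl(\exp(2\pi i\xi)\bigr)=\sum_{\varpi\in P}\jmath(\xi+\varpi)^\kappa
\]
at all these classes. This holds at every level, hence for all real $\xi$, and hence for complex $\xi$ near zero. There, $|\jmath(\xi+\varpi)|\le{\rm const}\cdot|\xi|/|\varpi|$, for $\varpi\ne0$. So, $G=(1+o(1))\cdot\jmath^\kappa$ on a fixed complex neighborhood of the identity. For large $a$, it contains $t_\rho$.

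The symmetric function $L:=\log(\jmath)$ is analytic in $\sigma_j:=\log(e_j)$ on this neighborhood. The moment generating function of $\ul s$ at a small argument $\theta$ is
\[
(1+o(1))\cdot\exp\Bigl(\kappa\cdot\bigl(L(\log(b)+\theta)-L(\log(b))\bigr)\Bigr).
\]
Therefore, after centering and division by $\sqrt\kappa$, the variable $\ul s$ converges to a normal distribution whose covariance is the Hessian of $L$ at $\log(b)$.

This Hessian is non-degenerate. Write $\eta:=2\pi i\xi$. Along the ray $\eta=u\rho$, $u\ge0$, its determinant is an analytic function of $u$. For $u\to\infty$, we have
\[
\sigma_j=\eta_1+\cdots+\eta_j\q\hbox{and}\q L=\rho(\eta)-\sum_{\alpha>0}\log\bigl(\alpha(\eta)\bigr),
\]
up to terms which decay exponentially together with their derivatives. So, the determinant is positive for large $u$. Thus, it does not vanish at $u=2\pi i/a$, if $a$ is large.

For general $C$, the components are independent, and the rescaled variable again has a non-degenerate normal limit. The expectation in the lemma is the integral over $y\in[0,2]$ of the probabilities of the sets $\{\,h(\ul s)\le y<h(\ul s-M\cdot\ul1)\,\}$. Such a set contains no two points whose difference is at least $M$ in every entry. Divide the rescaled space into cubes of side length $\varepsilon$. For large genera, the set meets at most two cubes in each diagonal chain. Its probability is thus at most ${\rm const}\cdot\varepsilon+o(1)$.
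\end{proof}

\begin{Prop}
\label{prop:Transfer}
Fix $a$ as in Lemma {\rm\ref{lem:CLT}}. Let $\La$ and $\La'$ be dominant of level $a-r$ and type zero, $\Xi:=(\hr+\La)/a$, and $\Xi':=(\hr+\La')/a$. Then,
\[
\Phi(\Xi,\tau)\le\Phi(\Xi',\tau-A/a)+o(1).
\]
\end{Prop}
\begin{proof}
Let ${\mathcal D}(\ul s)$ be the finite set of dominant $\La$ of level $a-r$ for which $\La\otimes\W_{\ul y}$ has type zero, and $u(\La):=\chi_\La(t_\rho)>0$. In \eqref{eq:Verlinde}, $|\delta(t_\mu)|$ is minimal exactly at the central translates of $t_\rho$, and all the characters attain their maximal modulus there. So, there is a constant $\gamma$, depending on the genera, such that
\[
h^0(\La\otimes\W_{\ul y})=(1+o(1))\cdot\gamma\cdot u(\La)\cdot b^{\ul s},\q\La\in{\mathcal D}(\ul s),
\]
uniformly in $\ul s$. Set $\varphi_{\ul s}(\La,\tau):=f_{\ul s}(\La,\tau)/(\gamma\cdot u(\La)\cdot b^{\ul s})\in[0,2]$. Proposition \ref{prop:Approx} becomes
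\[
\EE\,\varphi_{\ul s}(\La,a\tau)-o(1)\le\Phi(\Xi,\tau)\le\EE\,\varphi_{\ul s}(\La,a\tau-A)+o(1).
\]
It remains to show that $\EE\,\varphi_{\ul s}(\La,\tau)$ is independent of $\La$, up to $o(1)$. We drop $\tau$ from the notation.

Let $\ul s^+$ arise from $\ul s$ by adding a point with label $j$. We move this point into a point $x\in\Sigma$ on its component. The dimension of the space where $v\ge\tau$ can only grow. The flag at $x$ filters $\bigwedge^jE_x$ by subbundles with graded pieces $\Oh(\epsilon)$, $\epsilon$ running through the weights of $\bigwedge^j\C^r$. A class which is not dominant is negative on one of the $\PP^1$-bundles and contributes no sections. So,
\[
f_{\ul s^+}(\La)\le\sum_{\La+\epsilon\ {\rm dominant}}f_{\ul s}(\La+\epsilon).
\]
By the Pieri rule for fusion, $\sum u(\La+\epsilon)=b_j\cdot u(\La)$. The inequality therefore reads
\begin{equation}
\label{eq:Markov}
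\varphi_{\ul s^+}\le P_{x,j}\,\varphi_{\ul s},
\end{equation}
for a Markov operator $P_{x,j}$ which moves only $\la_x$. By the Pieri rule for the dual representation, it preserves the measure $u^2$. Let $h(\ul s)$ be the mean of $\varphi_{\ul s}$ over ${\mathcal D}(\ul s)$ for this measure, and $h(\ul s):=2$, if $\ul s$ has a negative entry. By \eqref{eq:Markov}, $h$ is non-increasing.

On the weights at $x$, the chain $P_{x,1}$ is irreducible of period $r$. So, for large exponents $M_x$, the operator $\prod_xP_{x,1}^{M_x}$ is close to the average over the $\La$ with prescribed central characters of all the $\la_x$. We average over exponents whose sum on each component is a fixed multiple $M$ of $r$, taking all possible residues modulo $r$ equally often. For every $\varepsilon>0$, this gives an $M$, independent of the genera, with
\[
\varphi_{\ul s}(\La)\le h(\ul s-M\cdot\ul1)+\varepsilon,\q\La\in{\mathcal D}(\ul s).
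\]
By Lemma \ref{lem:CLT}, $\EE\,\varphi_{\ul s}(\La)\le\EE\,h(\ul s)+o(1)$, for every $\La$ of type zero. The mean of the left hand sides is $\EE\,h(\ul s)$, and it is formed with finitely many fixed positive weights. So, each of them equals $\EE\,h(\ul s)+o(1)$.
\end{proof}

The next theorem is the estimate which we will apply to nodal curves.

\begin{Thm}
\label{thm:MainAux}
Fix a compact subset $K\subset{\mathfrak P}$ and $\varepsilon>0$. If the genera of all components of $C$ are large, then every test satisfies
\[
S(\Xi)\le3A,\q\Xi\in{\mathfrak P},\q\q\hbox{and}\q\q S(\Xi)\le\Bigl(\frac1{2r+2}+\varepsilon\Bigr)\cdot A,\q\Xi\in K.
\]
\end{Thm}
\begin{proof}
By Proposition \ref{prop:Pairing}, $\Phi(\Xi_*,\tau)$ vanishes for $\tau>(A+2\beta)/(r+1)$. Every $\Xi\in{\mathfrak P}$ fits into a relation $\Xi_*=\theta\Xi+(1-\theta)\Xi''$ with $\theta=1/(2r+2)$ and $\Xi''\in{\mathfrak P}$. By log-concavity and Lemma \ref{lem:Base}, $\Phi(\Xi,\tau)=0$, for $\tau\ge3A$. This proves the first inequality.

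Now, choose a small $\theta>0$ and a large odd multiple $a$ of $r+1$. Then, $\Xi_*$ is one of the classes in Proposition \ref{prop:Transfer}. For every $\Xi\in K$, there is such a class $\Xi'=(1-\theta)\Xi+\theta\Xi''$ with $\Xi''$ close to $\Xi$. By log-concavity,
\[
\Vol\bigl(\Xi',(1-\theta)\tau\bigr)\ge\Vol(\Xi,\tau)^{1-\theta}\cdot\Vol(\Xi'')^\theta.
\]
By \eqref{eq:Haar}, the ratios of the volumes of $\Xi$, $\Xi'$, and $\Xi''$ are close to one. So, for large $a$ and large genera,
\[
\Phi(\Xi,\tau)\le\Phi\bigl(\Xi',(1-\theta)\tau\bigr)+\theta\le\Phi\bigl(\Xi_*,(1-\theta)\tau-A/a\bigr)+2\theta.
\]
Integration over $[0,3A]$ gives $S(\Xi)\le(S(\Xi_*)+A/a)/(1-\theta)+6\theta A$. We conclude with Proposition \ref{prop:Pairing} and Lemma \ref{lem:Base}.
\end{proof}

\section{Moduli spaces on nodal curves}

Let $(C_0,x_0)$ be a stable pointed curve and $0\le d<r$. Let $\varpi_d$ be the $d$-th fundamental weight, with $\varpi_0=0$, and $R_m$ the space of conformal blocks for $\mathfrak{sl}_r$ of level $2rm$ with the weight $2rm\varpi_d$ at $x_0$. These spaces form vector bundles in families \cite{TUY}, and $R:=\bigoplus_mR_m$ is an algebra \cite{Man}. We set
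\[
M(C_0):=\Proj(R).
\]
For a smooth curve, $R$ is the anticanonical algebra of the moduli space of semistable bundles with determinant $\Oh(-dx_0)$ \cite{BL,Pau}. Every moduli space with fixed determinant is isomorphic to one of these. For $d=0$, $M(C_0)$ is the degeneration of \cite{BG}.

Suppose that $C_0$ has $c\ge1$ nodes. Let $C$ be its normalization and $\Sigma$ the preimage of the nodes. By Manon's theorem \cite{Man}, the factorization rules define a filtration of $R$ with the following graded algebra $R^0$. It consists of the conformal blocks on $C$ which have the same levels and weights at $x_0$ as before and dual weights at the two branches of each node. We set
\[
M^0(C_0):=\Proj(R^0).
\]
The algebra of all conformal blocks on a pointed curve is finitely generated (\cite{MY}, Theorem 1.1). So, the same is true for $R^0$, which is an algebra of invariants of a diagonalizable group, and for $R$.

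A \emph{Fano variety} $X$ is a normal projective variety with log terminal singularities and ample anticanonical $\Q$-divisor. For a divisorial valuation $w$, let $A_X(w)$ be its log discrepancy. Let $S_X(w)$ be the limit of the average of $w/m$ over a basis of $H^0(X,-mK_X)$ which is adapted to $w$. We will use the following criterion (\cite{Zh}, Theorem 1.1 and Corollary 4.14, together with \cite{LWX}). If a reductive group acts on $X$, and $A_X(w)\ge S_X(w)$ holds for all invariant divisorial valuations, with equality only for valuations induced by one parameter subgroups, then $X$ is K-polystable.

\begin{Thm}
\label{thm:Main}
Fix $r\ge3$ and $c\ge1$. There is a number $g_0$ with the following property. Let $C_0$ be a connected projective curve with $c$ nodes, none of which is separating, and whose components have geometric genus at least $g_0$. Then, for every $d$ and every smooth point $x_0$, the following assertions hold.
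\par
{\rm i)} The variety $M^0(C_0)$ is a K-polystable Fano variety. It carries a K\"ahler--Einstein metric.
\par
{\rm ii)} The variety $M(C_0)$ is a K-semistable Fano variety, and $M^0(C_0)$ is its K-polystable degeneration.
\end{Thm}
\begin{proof}
We write $M^0:=M^0(C_0)$ and begin with its geometry. Conformal blocks on $C$ with the given weight at $x_0$ are sections on the stack of bundles with determinant $\Oh(-dx_0)$ and flags at $\Sigma$ \cite{LS,Pau}. Renumbering one chain and twisting by a line bundle identifies this stack with $\X$. This rotates the coordinates at one point. Let $\Pi$ be the lattice of classes of level zero and type zero which satisfy the resulting matching conditions at the nodes. It has rank $c(r-1)$, and
\[
R^0_m=\bigoplus_{\chi\in\Pi}H^0(\X,2m\hr+\chi).
\]
Let $\TT$ be the torus with character group $\Pi$ and $Y^\circ\lra X^\circ$ the corresponding $\TT$-torsor. Equivariantly, its anticanonical bundle is the pullback of the ample bundle $2\hr$. The associated $\C^\star$-torsor over $Y^\circ$ is quasi-affine, and its algebra of functions is $R^0$. So, it is an open subset of the normal variety $\Spec(R^0)$ whose complement has codimension at least two. Hence, the same is true for $Y^\circ\subset M^0$, the divisor $-K_{M^0}$ is $\Q$-Cartier and ample, and $R^0$ is the anticanonical algebra.

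Let $\mu$ be the probability measure on ${\mathfrak P}\cap(\hr/r+\Pi\otimes{\mathbb R})$ whose density is proportional to $\Vol(\Xi)$. We claim that its barycenter is $\hr/r$. A given node lies on an oriented cycle in the dual graph. We rotate the coordinates by one step at the outgoing branches of this cycle and by one step in the opposite direction at the incoming ones. This preserves the matching conditions, because duality reverses the direction of rotation. It is induced by an automorphism of $\X$. In fact, on each component of the cycle, we renumber two chains in opposite directions, which keeps the degree, and restore the determinant by a twist. So, $\mu$ is invariant. The coordinates of the barycenter at the given node are therefore all equal, as claimed.

Next, let $w$ be a $\TT$-invariant divisorial valuation on $M^0$. Suppose first that it is trivial on $\C(X^\circ)$. Then, it is induced by a one parameter subgroup $\zeta$ of $\TT$, and
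\[
w(s)-m\cdot A_{M^0}(w)=\langle\chi,\zeta\rangle,\q s\in H^0(\X,2m\hr+\chi)\setminus\{0\}.
\]
Every $\chi$ occurs for large $m$, so that $A_{M^0}(w)>0$. By the claim on the barycenter, $A_{M^0}(w)=S_{M^0}(w)$.

Otherwise, the restriction of $w$ to $\C(X^\circ)$ is divisorial. By semistable reduction for parabolic bundles \cite{MS}, it is, after rescaling, induced by a test $(B,Z,\phi)$ for which the general point of $Z$ is $\hr$-semistable. Near that point, the pullback of the torsor is $B\times\TT$. There, $w$ extends to a valuation $h\cdot\chi\mapsto\ord_Z(h)+\langle\chi,\zeta\rangle$, for some rational one parameter subgroup $\zeta$. The difference between the order of an $m$-anticanonical section and $m$ times the log discrepancy does not depend on the birational model and is preserved under finite extensions of the function field. Thus,
\begin{equation}
\label{eq:Order}
w(s)-m\cdot A_{M^0}(w)=\ord_Z\bigl(\phi^\star(s)\bigr)-m\cdot A+\langle\chi,\zeta\rangle,\q s\in H^0(\X,2m\hr+\chi).
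\end{equation}
Some section with $\chi=0$ does not vanish along $Z$. This gives $A_{M^0}(w)\ge A>0$. Using a $\TT$-equivariant resolution, we see that $M^0$ is a Fano variety.

The lifts of the elements of $\Gamma$ to the torsor form a reductive group $\widetilde\Gamma$, an extension of $\Gamma$ by $\TT$, which acts on $M^0$. Assume that $w$ is $\widetilde\Gamma$-invariant. By \eqref{eq:Order}, we then have $\ord_Z(\phi^\star(s))=v(s)$ on every summand of $R^0$. We average \eqref{eq:Order} over an adapted basis of eigenvectors and let $m$ tend to infinity. The term with $\zeta$ disappears, by the claim on the barycenter. We obtain
\[
A_{M^0}(w)-S_{M^0}(w)=A-2r\int S(\Xi)\,d\mu(\Xi).
\]
By \eqref{eq:Haar}, there is, for every $\varepsilon>0$, a compact subset $K\subset{\mathfrak P}$ with $\mu(K)\ge1-\varepsilon$, for all large genera. Theorem \ref{thm:MainAux} gives
\[
A_{M^0}(w)-S_{M^0}(w)\ge\Bigl(\frac1{r+1}-8r\varepsilon\Bigr)\cdot A.
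\]
This is positive for small $\varepsilon$. There are only finitely many dual graphs and values of $d$, so that one bound $g_0$ works for all of them. The criterion shows that $M^0$ is K-polystable. By \cite{LXZ}, it carries a K\"ahler--Einstein metric. This proves i).

For ii), note that the anticanonical algebra $R^0$ of a Fano variety is Gorenstein with canonical module $R^0(-1)$, and that $\C^\star$ acts freely on its spectrum in codimension one. These properties pass to flat graded deformations. So, the Rees algebra of the filtration of $R$ defines a $\Q$-Gorenstein degeneration of $M(C_0)$ to $M^0$, polarized by the anticanonical class. Log terminality and K-semistability are open in such families \cite{BLX}. Thus, $M(C_0)$ is a K-semistable Fano variety with anticanonical algebra $R$. Its K-polystable degeneration is unique \cite{LWX}.
\end{proof}

\begin{Cor}
\label{cor:Limit}
Let $(C_0,x_0)$ be as in the theorem, and let a smoothing of it over a pointed smooth curve be given. Then, the moduli spaces of semistable bundles of rank $r$ with fixed determinant of degree $-d$ on the nearby fibers are K-semistable. Their K-polystable limit is $M^0(C_0)$. In particular, it does not depend on the smoothing.
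\end{Cor}
\begin{proof}
Over the local ring of the base, the algebra of conformal blocks is flat. By Nakayama's lemma, it is finitely generated. As in the proof of ii), it defines a $\Q$-Gorenstein family with special fiber $M(C_0)$. We apply the openness of K-semistability \cite{BLX} and the uniqueness of K-semistable limits up to S-equivalence \cite{BX}.
\end{proof}

\begin{Rem}
\label{rem:Sep}
The absence of separating nodes was used only to locate the barycenter. For every connected curve with $c\ge1$ nodes whose components have geometric genus at least $g_0$, the proof shows that $M^0(C_0)$ is a Fano variety. It is K-polystable if and only if the barycenter of $\mu$ is $\hr/r$, i.e., if and only if its Futaki character vanishes on $\TT$.
\end{Rem}

\section*{Summary and outlook}

In every rank $r\ge3$, we have determined the K-polystable limit of ${\mathcal{SU}}_C(r,d)$ on entire boundary strata of $\ol{\mathcal M}_g$. For large $g$, they include the stratum of all irreducible curves with one node. In contrast to the spaces of \cite{MCS}, the limit involves no choice of a polarization or a representation. We have not made the bound $g_0$ explicit. We have not treated curves with components of small genus, and, for separating nodes, we have only the criterion of Remark \ref{rem:Sep}. For other structure groups, one would need substitutes for the minuscule Hecke correspondence in Theorem \ref{thm:Frob} and for the Heisenberg group in Lemma \ref{lem:Heisenberg}.

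\section*{Appendix}

\renewcommand\thesection{\Alph{section}}
\setcounter{section}{1}
\setcounter{Rem}{0}
Let $\widetilde X$ be a smooth complex projective variety of dimension $n$, $H$ a very ample divisor, and $D$ a $\Q$-divisor. We normalize volumes by $\Vol(D):=\lim h^0(jD)/j^n$. Choose a model and a sequence of closed points as in the proof of Proposition \ref{prop:Approx}. We write $\widetilde X_p$ for the geometric fibers and $\Vol_p$ for volumes on them.

\begin{Prop}
\label{prop:ModP}
Let $D_p$ be divisors on the model, such that $D_p-pD$ lies in a finite set. Let $\B_p$ be vector bundles of rank $e$ on $\widetilde X_p$ which admit injections
\[
\Oh(-bH)^{\oplus e}\lra\B_p\lra\Oh(bH)^{\oplus e},
\]
for fixed $b$ and $e$. Then, $h^0(\widetilde X_p,\B_p(D_p))/(ep^n)$ converges to $\Vol(D)$.
\end{Prop}
\begin{proof}
By the injections, we may assume that $\B_p$ is the structure sheaf. Semicontinuity shows that the lower limit is at least $\Vol(D)$.

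Fix a rational number $\varepsilon>0$ and set $D':=D+\varepsilon H$. For large $p$, the divisor $pD'-D_p$ is ample. Choose a flag of general complete intersections of members of $|H|$ on $\widetilde X_p$. Then, $h^0(D_p)$ is at most the number of lattice points in $p$ times the Okounkov body of $D'$ \cite{LM}. These convex bodies lie in a cube whose size is bounded in terms of intersection numbers. So,
\[
h^0(\widetilde X_p,D_p)\le p^n\cdot\Vol_p(D')+O(p^{n-1}).
\]

It remains to bound $\Vol_p(D')$. For large $i$, the sheaf $F^i_\star(\omega_{\widetilde X_p})\otimes\Oh((n+1)H)$ is $0$-regular, by Serre vanishing, and hence globally generated. By duality, $F^i_\star(\Oh_{\widetilde X_p})$ injects into a sum of $p^{in}$ copies of $\Oh(K_{\widetilde X}+(n+1)H)$. Let $j>0$ be such that $jD'$ is integral. Tensorizing with $\Oh(jD')$ and letting $i$ tend to infinity, we get
\[
j^n\cdot\Vol_p(D')\le h^0\bigl(\widetilde X_p,jD'+K_{\widetilde X}+(n+1)H\bigr).
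\]
For fixed $j$, the right hand side eventually takes its value in characteristic zero. So, $\limsup_p\Vol_p(D')\le\Vol(D')$. Finally, we let $\varepsilon$ tend to zero.
\end{proof}

\begin{Rem}
The bundles $\B$ and $\B^\vee$ of Section \ref{sec:Vol} admit the required injections. We choose them for a generic tuple in characteristic zero and spread them out.
\end{Rem}

\end{document}
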